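\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\hl}{\widehat{\mathfrak{l}}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
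\DeclareMathOperator{\End}{End}

\title{Fixed point resolution and Coxeter lifts of simple currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B69; Secondary 17B67, 22E67, 81T40}
\keywords{Simple current extensions, WZW models, modular $S$-matrix, orbit Lie algebras, affine pinnings, Coxeter elements}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected semisimple group, and let $A$ be a subgroup of its center. At suitable levels, the affine vertex algebra of $G$ has a simple current extension by $A$, the chiral algebra of the WZW model on $G/A$. In 1996, Fuchs, Schellekens and Schweigert conjectured a closed formula for its modular $S$-matrix. We show that the conjecture is false. For a quotient of $SL_2^9$ by $(\Z/2\Z)^4$ at level $2$, their formula gives a fusion coefficient equal to $-1/2$. We then prove a corrected formula for all these models. The correction is a single $2$-cocycle, which we compute from a lattice pairing attached to a Coxeter element. As an application, we show that the original formula holds for all models with fundamental group $A$ if and only if $A$ does not contain $(\Z/2\Z)^4$. In particular, it holds whenever $G$ is almost simple.
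\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Simple current extensions and their modules}
Let $G$ be a simply connected semisimple complex group. Fix a positive integer level for each simple factor, and let $V$ be the corresponding simple affine vertex operator algebra. Its irreducible modules $H_\la$ are indexed by a finite set $P$ of dominant weights. Their characters transform under $\tau\mapsto-1/\tau$ by the Kac--Peterson matrix $S$.

The center of $G$ is isomorphic to a group $\Om$ of symmetries of the affine Dynkin diagram, so it acts on $P$. The modules $J_\om=H_{\om\cdot0}$, for $\om\in\Om$, are called \emph{simple currents}. We call a subgroup $A\subset\Om$ \emph{even} if $J_\om$ has integral conformal weight for all $\om\in A$. In this case
\[
V_A=\bigoplus_{\om\in A}J_\om
\]
is again a rational vertex operator algebra. It is the chiral algebra of the WZW model on $G/A$, a group with fundamental group $A$. Zhu's theorem \cite{Zhu} attaches to $V_A$ a modular matrix $\tS$, indexed by its irreducible modules. By Huang's theorem \cite{Hu}, the Verlinde sums
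\begin{equation}\label{eq:verlinde}
\sum_N\frac{\tS_{M_1N}\,\tS_{M_2N}\,\tS_{M_3N}}{\tS_{V_A,N}}
\end{equation}
are the fusion coefficients of $V_A$. In particular, they are non-negative integers.

Let $P_A\subset P$ be the set of weights that are trivial on $A$. Each irreducible $V_A$-module is built from the $H_\la$ with $\la$ in one $A$-orbit in $P_A$. If $A$ acts freely on $P_A$, there is one module for each orbit, and $\tS$ has the entries $|A|\,S_{\la\mu}$.

The first example with a fixed point is $G=SL_2$ at level $4$, with $A=\Z/2\Z$. Then $V_A=H_0\oplus H_4$ is the affine vertex algebra of $SL_3$ at level $1$. The weight $2$ is fixed, and $H_2$ carries two different $V_A$-module structures. They have the same character as $V$-modules. So the transformation of these characters does not determine $\tS$.

\subsection{The problem}
What is $\tS$ in the presence of fixed points? This is known as the problem of \emph{fixed point resolution}. Fuchs, Schellekens and Schweigert proposed the following answer \cite[(5.1) and \S6]{FSSb}.

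For each $\om\in\Om$ they define a unitary matrix $S^\om$, indexed by the weights fixed by $\om$. For a simple factor, it is a phase times the Kac--Peterson matrix of a smaller affine Lie algebra, the \emph{orbit Lie algebra}. For several factors one takes the tensor product (Section~\ref{subsec:orbit}). They also define a pairing $F$ on the stabilizer $A_\la$ of a weight $\la$. Its radical $U_\la$ is the \emph{untwisted stabilizer}. Consider the pairs $(\la,\Psi)$, where $\la$ runs over representatives of $P_A/A$ and $\Psi$ is a character of $U_\la$. The conjecture is that these pairs label the irreducible $V_A$-modules, and that
\begin{equation}\label{eq:FSS}
\tS_{(\la,\Psi),(\mu,\Phi)}=\frac{|A|}{\sqrt{|A_\la|\,|U_\la|\,|A_\mu|\,|U_\mu|}}\sum_{\om\in U_\la\cap U_\mu}\Psi(\om)\,S^\om_{\la\mu}\,\overline{\Phi(\om)}.
\end{equation}
We say that \emph{the FSS formula holds for $V_A$} if this is true for some choice of representatives, and some labelling in which the module $(\la,\Psi)$ contains $H_\la$.

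In the example above, $S_{22}=-1/\sqrt3$ and $S^\om=(i)$. So \eqref{eq:FSS} gives the entries $e^{\pm2\pi i/3}/\sqrt3$, which are correct for $SL_3$ at level $1$. In general, the right hand side of \eqref{eq:FSS} is symmetric and unitary, and it satisfies the relations of the modular group \cite{FSSb}. Its Verlinde sums were checked to be non-negative integers in many cases, but this was not known in general \cite{FSSb,Sche}.

\subsection{Main results}
Our first result is a counterexample. Index the factors of $SL_2^9$ by the boxes of a $3\times3$ grid, so that $\Om$ is the group of subsets of the grid.

\begin{introthm}\label{thm:A}
Let $G=SL_2^9$, with level $2$ in each factor. Let $A\cong(\Z/2\Z)^4$ be the group of subsets that meet every row and every column in an even number of boxes. Then $A$ is even, and one of the Verlinde sums of the right hand side of \eqref{eq:FSS} equals $-1/2$. In particular, the FSS formula does not hold for $V_A$.
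\end{introthm}

The proof is a short computation, which can be read independently of Sections~\ref{sec:lifts}--\ref{sec:S}. It is given in Section~\ref{subsec:counter}.

\subsection*{The correct formula}
Let $\kappa$ be the invariant form given by the levels. An element $\om\in\Om$ acts on the Cartan subalgebra $\ft$ by an affine map $x\mapsto w_\om x+\varpi_\om$. The element $w_\om$ is a Coxeter element of a Levi subgroup, and $\varpi_\om$ lies in the image of $1-w_\om$. We invert $1-w_\om$ on this image and put
\begin{equation}\label{eq:F}
F(\om,\eta)=\exp\Big(2\pi i\,\kappa\big((1-w_\om)^{-1}\varpi_\om,\ \varpi_\eta\big)\Big).
\end{equation}
On each stabilizer $A_\la$, this is the pairing of \cite{FSSb} (Lemma~\ref{lem:covariance}).

The elements of $A$ that fix some weight in $P$ form a subgroup $A_*$ (Lemma~\ref{lem:star}). Let $c$ be a $2$-cocycle on $A_*$. A \emph{$c$-character} of a subgroup $U\subset A_*$ is a function $\Psi\colon U\to\CC^\times$ with
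\[
\Psi(\om)\Psi(\eta)=c(\om,\eta)\,\Psi(\om\eta).
\]

\begin{introthm}\label{thm:B}
Let $G$ be any simply connected semisimple group, with any positive levels, and let $A\subset\Om$ be even.
\begin{enumerate}[(1)]
\item The pairing $F$ is an alternating bicharacter on $A_*$ with values in $\{\pm1\}$. So there is a bicharacter $c\colon A_*\times A_*\to\{\pm1\}$ with $F(\om,\eta)=c(\om,\eta)/c(\eta,\om)$.
\item Fix any such $c$, and any representatives $\la$ of $P_A/A$. The irreducible $V_A$-modules that contain $H_\la$ can be labelled by the $c$-characters $\Psi$ of $U_\la$, in such a way that $\tS$ is given by \eqref{eq:FSS}.
\end{enumerate}
\end{introthm}

This is proved in Section~\ref{subsec:proofB}. So the matrices $S^\om$ are the right ones, and only the characters have to be changed. All ingredients are explicit. Together with \eqref{eq:verlinde}, the theorem also gives the fusion rules of $V_A$.

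\subsection*{Ordinary characters}
On each single group $U_\la$, the cocycle $c$ is a coboundary. The FSS formula follows if these trivializations can be chosen to agree on all intersections. We determine the fundamental groups for which the formula is always valid.

\begin{introthm}\label{thm:C}
Let $A$ be a finite abelian group.
\begin{enumerate}[(1)]
\item Suppose that $A$ has no subgroup isomorphic to $(\Z/2\Z)^4$. Then the FSS formula holds for $V_A$, for every $G$, all levels, and every embedding of $A$ as an even subgroup of $\Om$.
\item Otherwise, there are $G$, levels, and such an embedding for which the FSS formula does not hold.
\end{enumerate}
\end{introthm}

See Section~\ref{subsec:proofC}. Part (1) proves the conjecture when $G$ is almost simple, when $A$ is cyclic, and when $16\nmid|A|$. It also shows that the group $A$ in Theorem~\ref{thm:A} is as small as possible.

\subsection{Idea of the proof}
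The group $A$ is the group of components of the loop group of $G/A$. Y.~W.~Li \cite{Li} studied how to lift this group to monomial loops $\dot w\,t^{\varpi}$. His key idea is to impose on every lift the relation
\begin{equation}\label{eq:normalization}
\dot w^{\,r}=\exp(\varpi)^{r(r-1)/2},
\end{equation}
where $r$ is the order of $\om$. This relation is automatic in type $A$, and it is stable under gluing simple factors. He then compares such lifts with affine pinnings, and describes the obstruction with the inverse of $1-w$ for a Coxeter element $w$.

We apply this method to the action of loops on $V_A$-modules. We take $\dot w$ in a subgroup $L_\om\subset G$ that is a product of special linear groups. Then \eqref{eq:normalization} holds, and we obtain an operator $g_\om$ on every $V_A$-module. This choice has three consequences.

First, \eqref{eq:normalization} implies that $g_\om$ preserves an affine pinning, up to a few signs that we can list. So its trace is given by characters of the orbit Lie algebra (Proposition~\ref{prop:twining}). As in \cite{Li}, types $B$ and $C$ need a correction. Second, the affine Lie algebra of $L_\om$ has at most one weight fixed by $\om$. This forces the trace of $g_\om$ to be proportional to one of Zhu's trace functions (Proposition~\ref{prop:factor}). So the same trace transforms both by $S^\om$ and by $\tS$.

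Third, the $g_\om$ act projectively on the highest weight vectors of weight $\la$, with a cocycle that \emph{does not depend on $\la$} (Proposition~\ref{prop:cocycle}). This is the cocycle $c$. In Theorem~\ref{thm:A} it is the cocycle of the Pauli matrices on $\CC^2\otimes\CC^2$. Six of the groups $U_\la$ are then the rows and columns of the Mermin--Peres square \cite{Mer,Pe}, and they have no common trivialization.

\subsection{Earlier work}
Orbit Lie algebras were introduced in \cite{FSSa}, and we use the twining character formula proved there. It was expected in \cite{FSSb} that $S^\om$ comes from one-point functions on the torus. Bantay \cite{Ba} developed this point of view, and he interpreted $U_\la$ through a $2$-cocycle on $A_\la$. Such cocycles also appear in \cite{Mu,FRS,Ya}. They are attached to one weight at a time, and each is defined up to its own coboundary. Changing these coboundaries conjugates each $S^\om$ by a diagonal matrix. If such changes are allowed, then Theorem~\ref{thm:B} can always be rewritten with ordinary characters. So Theorem~\ref{thm:A} does not contradict these abstract results. It concerns the explicit formula for WZW models, in which the matrices $S^\om$ are prescribed.

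The subgroups $L_\om$ are known from the study of flat bundles on a torus \cite{Schw,BFM}. Commutators in central extensions of the loop group of $G/A$ were studied for simple $G$ by Toledano Laredo \cite{TL}. Meinrenken proved a symplectic Verlinde formula for non-simply connected groups, for surfaces with at most one boundary component \cite{Mei}. We only treat simple currents that come from the center, so we exclude the extra one of $E_8$ at level $2$. We do not treat coset models.

\subsection{Organization}
Section~\ref{sec:prelim} recalls the algebra $V_A$ and the matrices $S^\om$. In Section~\ref{sec:lifts} we define Coxeter lifts and compute their traces. Section~\ref{sec:cocycle} determines how the lifts multiply. Section~\ref{sec:S} proves Theorem~\ref{thm:B}, and Section~\ref{sec:ordinary} proves Theorems~\ref{thm:A} and~\ref{thm:C}.

\section{Preliminaries}\label{sec:prelim}

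This section sets up notation and states the results that we quote. Throughout, $\ee(x)=e^{2\pi ix}$ and $q=\ee(\tau)$.

\subsection{The group $\Om$}\label{subsec:omega}
Let $\fg=\bigoplus_i\fg_i$ be the Lie algebra of $G$. Let $T$ be a maximal torus, with Lie algebra $\ft$ and Weyl group $W$. Let $Q^\vee\subset P^\vee\subset\ft$ be the coroot and coweight lattices, and normalize $\exp\colon\ft\to T$ to have kernel $Q^\vee$. Let $(\ ,\ )$ be the invariant form for which the long roots of each factor have squared length $2$. If $k_i$ is the level of $\fg_i$, then $\kappa=k_i(\ ,\ )$ on $\fg_i$. The affine Lie algebra $\hg$ acts on $V$-modules by operators $X(m)$ with
\[
[X(m),Y(n)]=[X,Y](m+n)+m\,\delta_{m+n,0}\,\kappa(X,Y).
\]

Let $\Om\subset P^\vee\rtimes W$ be the stabilizer of the fundamental alcove. We write $\om(x)=w_\om x+\varpi_\om$, and we drop the subscripts when $\om$ is fixed. The map $\om\mapsto\exp(\varpi)$ identifies $\Om$ with the center of $G$. The action on $P$ is $\om\la=w\la+\kappa(\varpi,\cdot)$, and $P^\om$ denotes the set of fixed weights. The conformal weight of $J_\om$ is $\kappa(\varpi,\varpi)/2$. Thus
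\[
P_A=\{\la\in P:\la(\varpi_\om)\in\Z\text{ for all }\om\in A\}.
\]

Let $\ft^\om$ be the fixed space of $w$, and let $\ft_\om=(1-w)\ft$ be its orthogonal complement. Since $\om$ has finite order, it has a fixed point, so $\varpi\in\ft_\om$. Then
\[
o_\om=(1-w)^{-1}\varpi\in\ft_\om
\]
is the only fixed point of $\om$ in $\ft_\om$. It is the average of the points $\om^j(0)$. Definition \eqref{eq:F} reads $F(\om,\eta)=\ee(\kappa(o_\om,\varpi_\eta))$. For $\la\in P^\om$ we have
\begin{equation}\label{eq:restriction}
\la|_{\ft_\om}=\kappa(o_\om,\cdot),\qquad \la(\varpi)=\kappa(\varpi,\varpi)/2.
\end{equation}
The first equation follows from $(1-w)\la=\kappa(\varpi,\cdot)$. The second holds because $o_\om-\varpi=wo_\om$ has the same length as $o_\om$.

\begin{lem}\label{lem:star}
There is a weight $\la_*\in P$ that is fixed by every $\om\in\Om$ with $P^\om\neq\emptyset$. So $A_*$ is the stabilizer of $\la_*$ in $A$.
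\end{lem}

\begin{proof}
We may assume that $\fg$ is simple, of level $k$. In type $A_{n-1}$, an element of order $r$ has a fixed weight if and only if $r\mid k$. We take a weight fixed by an element of order $\gcd(n,k)$. In type $D_{2m}$, an element $\om\neq1$ acts freely on the four nodes with label $1$, and the other nodes have label $2$. So $P^\om\neq\emptyset$ forces $k$ to be even, and then we take $k/2$ times the fundamental weight of the middle node. In the other types, the subgroups of $\Om$ form a chain.
\end{proof}

\subsection{The algebra $V_A$}
From now on $A\subset\Om$ is even. For a $V$-module $M$, let $M^\la$ be the space of $\hg$-highest weight vectors of weight $\la$. So $M=\bigoplus_\la H_\la\otimes M^\la$.

\begin{fact}[{\cite{DLM,HLi,He,Ya}}]\label{fact:modules}
\begin{enumerate}[(1)]
\item The $V$-module $V_A$ has a structure of simple $A$-graded vertex operator algebra, unique up to isomorphism. It is rational and $C_2$-cofinite.
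\item If $M$ is an irreducible $V_A$-module, the weights $\la$ with $M^\la\neq0$ form one $A$-orbit in $P_A$.
\item Let $\la\in P_A$. For $\om\in A_\la$, fix a non-zero intertwining operator $\mathcal Y_\om$ from $J_\om\times H_\la$ to $H_\la$. It is unique up to a scalar. For a $V_A$-module $M$ and $v\in J_\om$, write
\[
Y(v,z)=\mathcal Y_\om(v,z)\otimes\rho_M(\om)\quad\text{on }H_\la\otimes M^\la.
\]
Then $\rho_M$ is a projective representation of $A_\la$, with a cocycle independent of $M$. The map $M\mapsto\rho_M$ is a bijection from the irreducible modules containing $H_\la$ to the irreducible projective representations with this cocycle.
\end{enumerate}
\end{fact}

Let $c_V$ be the central charge. For $v\in V_A$, let $o(v)$ be the mode of $Y(v,z)$ that preserves degrees, and put $Z_M(v,\tau)=\Tr_M\,o(v)\,q^{L_0-c_V/24}$. Zhu's change of coordinates gives a second grading operator $L[0]\in L_0+\sum_{n\geq1}\CC L_n$ on $V_A$.

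\begin{fact}[{\cite{Zhu}}]\label{fact:zhu}
The functions $Z_M(v,\tau)$ are holomorphic on the upper half plane. There is a unique matrix $\tS$, indexed by the irreducible modules, such that
\[
Z_M(v,-1/\tau)=\tau^m\sum_N\tS_{MN}\,Z_N(v,\tau)\qquad\text{whenever }L[0]v=mv.
\]
\end{fact}

\subsection{Cocharacters acting on modules}
For $\mu\in P^\vee$, conjugation by the loop $(-t)^{-\mu}$ gives an automorphism $\sigma_\mu$ of $\hg$. For a root vector $X_\alpha$ and $x\in\ft$, it is given by
\[
\sigma_\mu X_\alpha(m)=(-1)^{\alpha(\mu)}X_\alpha(m-\alpha(\mu)),\qquad \sigma_\mu x(m)=x(m)-\delta_{m,0}\,\kappa(\mu,x).
\]
We say that an invertible operator $E$ \emph{implements} an automorphism $\sigma$ if $EXE^{-1}=\sigma(X)$ for all $X\in\hg$.

Let $\Lambda\subset P^\vee$ be the preimage of $A$. It is an even lattice for $\kappa$. If $\mu\in\Lambda$ lies over $\om$, then $J_\om$ is the twist of $V$ by $\sigma_\mu$ \cite{HLi}. Let $v_\mu\in J_\om$ correspond to the vacuum. It spans the subspace of $J_\om$ of weight $\kappa(\mu,\cdot)$ and conformal weight $\kappa(\mu,\mu)/2$, and
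\begin{equation}\label{eq:extremal}
X_\alpha(m)v_\mu=0\ \ (m\geq-\alpha(\mu)),\quad x(m)v_\mu=0\ \ (m>0),\quad L_{-1}v_\mu=\mu(-1)v_\mu.
\end{equation}
In particular, $v_{\varpi_\om}$ is a highest weight vector. We take $v_0$ to be the vacuum.

\begin{lem}\label{lem:lattice}
On every $V_A$-module $M$, there are invertible operators $E_\mu$, for $\mu\in\Lambda$, with
\begin{equation}\label{eq:vertex}
Y(v_\mu,z)=e^{\sum_{n>0}\mu(-n)z^n/n}\,E_\mu\,z^{\mu(0)}\,e^{-\sum_{n>0}\mu(n)z^{-n}/n}.
\end{equation}
They have the following properties.
\begin{enumerate}[(1)]
\item $E_\mu$ implements $\sigma_\mu$.
\item $E_\mu E_\nu=(-1)^{\kappa(\mu,\nu)}E_\nu E_\mu$.
\item If $\dot w\in N_G(T)$ lifts $w\in W$, then $E_\mu E_\nu=aE_{\mu+\nu}$ and $\dot wE_\mu\dot w^{-1}=a'E_{w\mu}$, with non-zero scalars $a,a'$ that do not depend on $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $V_A$ is simple, the last two relations in \eqref{eq:extremal} show that $\ft$ and the $v_\mu$ generate the lattice vertex algebra of $(\Lambda,\kappa)$. Formula \eqref{eq:vertex}, part (2) and the first half of (3) hold in any module over it. So does (1) for the operators $x(m)$. The second half of (3) holds because $\dot wv_\mu$ is a multiple of $v_{w\mu}$.

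Now put $p=\alpha(\mu)$ and $X_\alpha(y)=\sum_mX_\alpha(m)y^{-m-1}$. The first relation in \eqref{eq:extremal} and the Jacobi identity give
\[
(y-z)^{-p}X_\alpha(y)\,Y(v_\mu,z)=(-z+y)^{-p}\,Y(v_\mu,z)X_\alpha(y).
\]
Insert \eqref{eq:vertex}, and move $X_\alpha(y)$ next to $E_\mu$. This produces the factor $(1-z/y)^p$ on the left and $(z-y)^p$ on the right. We get $y^{-p}X_\alpha(y)E_\mu=(-1)^pE_\mu X_\alpha(y)$, which completes (1).
\end{proof}

\subsection{Orbit Lie algebras}\label{subsec:orbit}
Suppose first that $\fg$ is simple, of level $k$, and identify $\ft$ with $\ft^*$ by $(\ ,\ )$. Let $K=k+h^\vee$, where $h^\vee$ is the dual Coxeter number, and fix $\om\in\Om$. For $\la\in P^\om$, put
\[
\xi_\la=(\la+\rho)/K-o_\om\in\ft^\om.
\]
Let $\breve W$ be the centralizer of $\om$ in $Q^\vee\rtimes W$. It acts as a reflection group on $o_\om+\ft^\om$, which we identify with $\ft^\om$. Determinants below are taken on this space. For $x\in\ft^\om$, put
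\[
N_\la(x,\tau)=\sum_{u\in\breve W}\det(u)\,\ee\big(K(u\xi_\la,x)\big)\,q^{K|u\xi_\la|^2/2},\qquad\breve\chi_\la=N_\la/D,
\]
where $D$ is the same sum for $k=0$ and $\la=0$.

An automorphism of $\hg$ is \emph{pinned over $\om$} if it permutes some system of Chevalley generators according to $\om$. An operator that implements it permutes the joint eigenspaces of $\ft$ and $L_0$. Its trace means the sum of its traces on the eigenspaces that it preserves.

\begin{fact}[{\cite{FSSa}}]\label{fact:twining}
Let $\theta$ be pinned over $\om$, and let $\la\in P^\om$. Let $\bar\theta$ be the operator on $H_\la$ that implements $\theta$ and fixes the highest weight vector. Then for $x\in\ft^\om$,
\[
\Tr_{H_\la}\bar\theta\,\ee(x(0))\,q^{L_0-c_V/24}=q^{k|o_\om|^2/2}\,\breve\chi_\la(x,\tau).
\]
\end{fact}

The $\breve\chi_\la$ are the normalized characters of the orbit Lie algebra. It has one simple root for each $\om$-orbit $O$ of simple affine roots. This root is $\sum_{a\in O}a$, or twice this sum if $O$ is a diagram of type $A_2$. There are three cases \cite{FSSa}. In each of them we define a unitary matrix $\breve S$, indexed by $P^\om$.

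\emph{The trivial case.} Here $\fg$ is of type $A$ and $\om$ generates $\Om$. Then $\ft^\om=0$, there is at most one fixed weight, $\breve\chi_\la=1$, and $\breve S=(1)$.

\emph{The twisted case.} Here $\fg$ is of type $B_{n+1}$ or $C_{2n}$ with $n\geq1$, and $\om\neq1$. The orbit Lie algebra is of type $A_{2n}^{(2)}$. In suitable orthonormal coordinates $y_1,\dots,y_n$ on $\ft^\om$, the sums $\sum_{a\in O}a$ are
\begin{equation}\label{eq:twisted-roots}
1-2y_1,\qquad y_1-y_2,\ \dots,\ y_{n-1}-y_n,\qquad y_n.
\end{equation}
So $\breve W$ is generated by the signed permutations and the translations by $\Z^n$. The coordinates of $K\xi_\la$ are $K/2-m_i$, where $m=m(\la)$ runs over the integer sequences $0<m_1<\dots<m_n<K/2$. The Kac--Peterson matrix is
\[
\breve S_{\la\mu}=(-1)^{n(n-1)/2}\Big(\frac2{\sqrt K}\Big)^{n}\det\Big(\sin\frac{2\pi m_i(\la)\,m_j(\mu)}K\Big)_{i,j}.
\]

\emph{The untwisted case.} In all other cases the orbit Lie algebra is untwisted, and its affine node is the orbit of the affine node of $\hg$. It equals $\hg$ if $\om=1$. If $\om\neq1$, it is of type $A$ when $\fg$ is, and of type $B$, $C$, $F$ or $G$ otherwise. Let $\breve W_0\subset\breve W$ be the stabilizer of the origin, and let $s$ be its number of reflections. Then
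\begin{equation}\label{eq:KP}
\breve S_{\la\mu}=C\,i^{s}\sum_{u\in\breve W_0}\det(u)\,\ee\big(-K(u\xi_\la,\xi_\mu)\big)
\end{equation}
for a constant $C>0$, and by \cite[Theorem~13.8]{Kac}
\begin{equation}\label{eq:KP-law}
\breve\chi_\la(x/\tau,-1/\tau)=\ee\big(k|x|^2/2\tau\big)\sum_\mu\breve S_{\la\mu}\,\breve\chi_\mu(x,\tau).
\end{equation}

\begin{defn}\label{defn:S-omega}
Put $\Delta_\om=\kappa(o_\om,o_\om)/2$. If $\fg$ is simple, let $S^\om=\ee(-3\Delta_\om)\,\breve S$, with an extra factor $\ee(-nk/4)$ in the twisted case. In general, $S^\om$ is the tensor product of these matrices over the simple factors.
\end{defn}

The phase is the one required in \cite{FSSb}; see Remark~\ref{rem:phase}. The next identity is the one used in \cite{FSSb} to define $F$.

\begin{lem}\label{lem:covariance}
For $\om,\eta\in\Om$ and $\la,\mu\in P^\om$, we have
\[
S^\om_{\eta\la,\mu}=F(\om,\eta)\,\ee(-\mu(\varpi_\eta))\,S^\om_{\la\mu}.
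\]
\end{lem}

\begin{proof}
We may assume that $\fg$ is simple. By \eqref{eq:restriction}, the factor in the statement is $\ee(-(\mu,\bar\varpi_\eta))$, where $\bar\varpi_\eta$ is the projection of $\varpi_\eta$ to $\ft^\om$. In the trivial and twisted cases, $\eta$ is a power of $\om$, so $\eta\la=\la$ and $\bar\varpi_\eta=0$.

In the untwisted case, $\eta$ induces a symmetry of the alcove of $\breve W$, with translation part $\bar\varpi_\eta$. This symmetry comes from a simple current of the orbit Lie algebra. Indeed, this is clear for $\om=1$. In type $A$ the symmetry is a rotation of the diagram, and in types $B$, $C$, $F$, $G$ there are no other symmetries. So the claim is the usual simple current symmetry of the Kac--Peterson matrix \cite[\S14.6.4]{DMS}.
\end{proof}

\section{Coxeter lifts}\label{sec:lifts}

We now choose a lift of each $w_\om$ to $G$. We show that it satisfies Li's normalization, and we use this to compute its traces.

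\subsection{A subgroup of type $A$}
For a subgroup $B\subset\Om$, let $\ft^B=\bigcap_{\om\in B}\ft^\om$, and let $\ft_B$ be its orthogonal complement. Let $L_B$ be the derived group of the centralizer of $\ft^B$ in $G$. We write $L_\om$ if $B=\langle\om\rangle$. Part (1) of the next lemma is essentially contained in \cite{Schw,BFM}.

\begin{lem}\label{lem:levi}
\begin{enumerate}[(1)]
\item The group $L_B$ is a product $\prod_jSL_{n_j}$, with Cartan subalgebra $\ft_B$. The group $B$ lies in the group $\Om$ of $L_B$, which is $\prod_j\Z/n_j\Z$, and it surjects onto each factor.
\item All weights in $P$ that are fixed by $B$ have the same restriction to $T\cap L_B$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The group $L_B$ is simply connected, since it is the derived group of a Levi subgroup of $G$. The pointwise stabilizer of $\ft^B$ in $W$ is the Weyl group of $L_B$. It contains $w_\om$ for all $\om\in B$, so its fixed space is exactly $\ft^B$. Hence $\ft_B$ is the Cartan subalgebra of $L_B$. Moreover $\varpi_\om\in\ft_\om\subset\ft_B$ is a coweight of $L_B$.

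The projection $\ft\to\ft_B$ commutes with $B$, and it maps the fundamental alcove of $G$ into that of $L_B$. So $B$ preserves the latter, which is a product of simplices. Now $B$ has only one fixed point in $\ft_B$, because $\ft^B\cap\ft_B=0$. Hence $B$ is transitive on the vertices of each simplex. This is only possible in type $A$, and only if $B$ surjects onto $\Z/n_j\Z$.

(2) The difference of two fixed weights is fixed by all $w_\om$, so it vanishes on $\ft_B$. Finally, $T\cap L_B$ is connected, since it is a maximal torus of $L_B$.
\end{proof}

\subsection{The normalization}
By Lemma~\ref{lem:levi}, the element $w_\om$ is an $n_j$-cycle in each factor of $L_\om$. In other words, it is a Coxeter element of $L_\om$.

\begin{defn}
A \emph{Coxeter lift} of $\om$ is an element $\dot w_\om\in L_\om\cap N_G(T)$ that lifts $w_\om$. We fix one for each $\om$, and put $\gamma_\om=\sigma_{\varpi_\om}\circ\Ad(\dot w_\om)$.
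\end{defn}

The automorphism $\gamma_\om$ permutes the root spaces of the simple affine roots according to $\om$. For $\la\in P^\om$, let $\bar g_\om$ be the operator on $H_\la$ that implements $\gamma_\om$ and fixes the highest weight vector.

\begin{lem}\label{lem:normalized}
If $\om$ has order $r$, then $\dot w_\om$ satisfies \eqref{eq:normalization}, and $\gamma_\om^r=1$.
\end{lem}

\begin{proof}
We apply the gluing argument of \cite[Proposition~4.2]{Li} inside $L_\om$. Let $y$ and $z$ be the components of $\dot w_\om$ and $\exp(\varpi)$ in a factor $SL_n$. Then $z$ generates the center, $r=mn$ for some $m$, and $y^n=(-1)^{n-1}=z^{n(n-1)/2}$. So $y^r=z^{r(n-1)/2}$. This equals $z^{r(r-1)/2}$, since the exponents differ by $n^2m(m-1)/2$. This proves \eqref{eq:normalization}.

In particular, $\dot w_\om^{\,r}$ is central in $G$, and not only in $L_\om$. Since $\om^r=1$, the translation parts cancel in $\gamma_\om^r$, and $\gamma_\om^r=\Ad(\dot w_\om^{\,r})=1$.
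\end{proof}

\subsection{Comparison with affine pinnings}
Let $O$ be an $\om$-orbit of simple affine roots. Then $\gamma_\om^{|O|}$ acts on the root spaces in $O$ by a scalar $s_O$. The automorphism $\gamma_\om$ is pinned if and only if all $s_O$ equal $1$.

\begin{lem}\label{lem:signs}
Let $\fg$ be simple. Then $s_O=1$, with the following exceptions.
\begin{enumerate}[(a)]
\item In the twisted case, $s_O=-1$ for the last orbit in \eqref{eq:twisted-roots}.
\item If $\fg$ is of type $D_{2m+1}$ with $m\geq2$ and $\om$ has order $4$, then $s_O=\pm1$ for the orbit $\{\alpha_m,\alpha_{m+1}\}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $O$ is a free orbit, then $s_O=1$ by Lemma~\ref{lem:normalized}; compare \cite[Lemma~5.2]{Li}. This covers $\om=1$, the types $A$ and $C_{2m+1}$, and the orbit of the affine node.

Suppose that $O=\{\alpha\}$ is a fixed simple root. Then $\alpha$ is orthogonal to the roots of $L_\om$, and $\gamma_\om$ acts on $X_\alpha$ through $\dot w_\om$. If $\alpha$ is long, then $\alpha+\beta$ is not a root for any root $\beta$ of $L_\om$, so $L_\om$ fixes $X_\alpha$. A short fixed root only occurs in the twisted case. In standard coordinates, for $B_{n+1}$ we have $\alpha=\eps_{n+1}$, and $L_\om$ has the roots $\pm\eps_1$. For $C_{2n}$ we have $\alpha=\eps_n-\eps_{n+1}$, and $L_\om$ has the roots $\pm(\eps_j+\eps_{2n+1-j})$. In both cases $X_\alpha$ is the zero weight vector of a three-dimensional representation of one factor $SL_2$, and the other factors fix it. So $s_O=-1$.

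The only other non-free orbits are $\{\alpha_j,\alpha_{2m+1-j}\}$, for $2\leq j\leq m$, in the situation of (b). Here $L_\om=SL_4\times SL_2^{m-1}$. The roots of $SL_4$ only involve $\eps_1,\eps_{m+1},\eps_{2m+1}$. The other factors have the roots $\beta_i=\eps_i+\eps_{2m+2-i}$ for $2\leq i\leq m$. If $j<m$, then $SL_4$ fixes the root vector of $\alpha_j=\eps_j-\eps_{j+1}$. So $\dot w_\om^{\,2}$ acts on it as $\prod_i\beta_i^\vee(-1)$, that is, by $(-1)^2=1$. For $j=m$, we have $s_O^2=1$ because $\gamma_\om^4=1$.
\end{proof}

We return to semisimple $\fg$. For $\la\in P^\om$, let $d_\la(\om)$ be the product of the signs $(-1)^{m_1(\la)+\dots+m_n(\la)}$ over the simple factors that fall into the twisted case. Each such factor has center $\Z/2\Z$. So $d_\la$ is a character of the stabilizer of $\la$.

\begin{prop}\label{prop:twining}
For $\la\in P^\om$ and $x\in\ft^\om$, define $\chi^\om_\la$ by
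\[
\Tr_{H_\la}\bar g_\om\,\ee(x(0))\,q^{L_0-c_V/24}=d_\la(\om)\,q^{\Delta_\om}\,\chi^\om_\la(x,\tau).
\]
The functions $\chi^\om_\la(\cdot,\tau)$ are linearly independent for each $\tau$, and
\[
\chi^\om_\la(x/\tau,-1/\tau)=\ee\big(\kappa(x,x)/2\tau\big)\,\ee(3\Delta_\om)\sum_{\mu\in P^\om}S^\om_{\la\mu}\,\chi^\om_\mu(x,\tau).
\]
\end{prop}

\begin{proof}
We may assume that $\fg$ is simple. Suppose first that we are not in the twisted case. We claim that $\chi_\la^\om=\breve\chi_\la$. If $\gamma_\om$ is pinned, this is Fact~\ref{fact:twining}. Otherwise we are in case (b) of Lemma~\ref{lem:signs}. Then $\gamma_\om$ is a pinned automorphism $\theta$, composed with the automorphism that changes the signs of the Chevalley generators for $\alpha_m$. The corresponding simple root of the orbit Lie algebra is $2(\alpha_m+\alpha_{m+1})$. So $\bar\theta$ has non-zero trace only on weights whose difference from the highest weight has an even coefficient at $\alpha_m$. Hence the sign change does not affect the trace. The transformation law now follows from \eqref{eq:KP-law}, and it is clear in the trivial case.

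In the twisted case, let $x_0=(\frac12,\dots,\frac12)\in\ft^\om$. By \eqref{eq:twisted-roots} and Lemma~\ref{lem:signs}, the automorphism $\gamma_\om\circ\Ad(\exp(-x_0))$ is pinned. So the trace in the statement is
\[
\ee(-\la(x_0))\,q^{\Delta_\om}\,\breve\chi_\la(x+x_0,\tau).
\]
Here $\ee(-\la(x_0))$ is $d_\la(\om)$ times a constant independent of $\la$. Next, we have
\[
N_\la(x+x_0,\tau)=\det\big(\vartheta_{m_i}(x_j,\tau)-\vartheta_{-m_i}(x_j,\tau)\big)_{i,j},
\]
where
\[
\vartheta_m(y,\tau)=\sum_{p\in K/2-m+K\Z}\ee\big(p(y+\tfrac12)\big)\,q^{p^2/2K}.
\]
Poisson summation gives
\[
\vartheta_m\Big(\frac y\tau,-\frac1\tau\Big)=\ee\Big(\frac{Ky^2}{2\tau}-\frac K4\Big)\sqrt{\frac{-i\tau}K}\sum_{m'\in\Z/K\Z}\ee\Big(-\frac{mm'}K\Big)\,\vartheta_{m'}(y,\tau).
\]
By the Cauchy--Binet formula, the functions $N_\la(x+x_0,\tau)$ transform by the matrix
\[
(-1)^{n(n-1)/2}\big(-i\sqrt{-i\tau}\,\big)^n\,\ee\big(K|x|^2/2\tau-nK/4\big)\,\breve S.
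\]
The same holds for $D$, with $K=h^\vee=2n+1$ and $\breve S=(1)$. Dividing, we get the matrix $\ee(k|x|^2/2\tau-nk/4)\,\breve S$, as claimed.

In all cases, linear independence holds because different $N_\la$ involve disjoint sets of exponentials in $x$.
\end{proof}

\begin{rem}[the phase]\label{rem:phase}
Let $\mathsf T$ be the diagonal matrix by which $\ee(L_0-c_V/24)$ acts on the $H_\la$ with $\la\in P^\om$. Under $\tau\mapsto\tau+1$, the $\chi^\om_\la$ transform by $\ee(-\Delta_\om)\mathsf T$. So Proposition~\ref{prop:twining} gives $(S^\om\mathsf T)^3=(S^\om)^2$. This relation is imposed in \cite{FSSb}, and no other non-zero multiple of $S^\om$ satisfies it.
\end{rem}

\section{Multiplying the lifts}\label{sec:cocycle}

For $\om\in A$, we define an operator on every $V_A$-module $M$ by
\[
g_\om=E_{\varpi_\om}\,\dot w_\om.
\]
It implements $\gamma_\om$, so it maps $M^\la$ to $M^{\om\la}$. If $\om\la=\la$, it acts on $H_\la\otimes M^\la$ as $\bar g_\om\otimes g_\om|_{M^\la}$. In this section we show that one cocycle governs all the spaces $M^\la$, and we compute its class.

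\subsection{One cocycle for all weights}
The subalgebra $V_{A_*}\subset V_A$ contains $v_{\varpi_\om}$ for all $\om\in A_*$. So these $g_\om$ act on all $V_{A_*}$-modules. By \eqref{eq:restriction}, the weight $\la_*$ lies in $P_{A_*}$. By Fact~\ref{fact:modules}, there is a $V_{A_*}$-module $M_*$ that contains $H_{\la_*}$.

\begin{prop}\label{prop:cocycle}
There is a $2$-cocycle $c\colon A_*\times A_*\to\CC^\times$ such that
\[
g_\om g_\eta=c(\om,\eta)\,g_{\om\eta}\quad\text{on }M^\la,
\]
for every $V_{A_*}$-module $M$, every $\la\in P$, and all $\om,\eta\in A_\la$.
\end{prop}

\begin{proof}
We have $\varpi_{\om\eta}=\varpi_\om+w_\om\varpi_\eta$. So Lemma~\ref{lem:lattice}(3) gives
\[
g_\om g_\eta=a\,g_{\om\eta}\,h,\qquad h=\dot w_{\om\eta}^{-1}\,\dot w_\om\dot w_\eta\in T,
\]
with a scalar $a$ that does not depend on $M$. Let $B=\langle\om,\eta\rangle$. All three Coxeter lifts lie in $L_B$, so $h\in T\cap L_B$. If $\la$ is fixed by $B$, then $\la(h)=\la_*(h)$ by Lemma~\ref{lem:levi}(2). We put $c(\om,\eta)=a\,\la_*(h)$. This is a cocycle, because it belongs to the projective action of $A_*$ on the non-zero space $M_*^{\la_*}$.
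\end{proof}

\subsection{The commutator}
The class of $c$ is determined by its commutator. We compute the commutator inside $L_{A_*}$, where every factor has a cyclic center.

\begin{prop}\label{prop:commutator}
For $\om,\eta\in A_*$, we have $c(\om,\eta)/c(\eta,\om)=F(\om,\eta)\in\{\pm1\}$.
\end{prop}

\begin{proof}
Write $L_{A_*}=\prod_jSL_{n_j}$, and let $\hl\subset\hg$ be its affine Lie algebra.

\emph{Step 1: reduction to $SL_n$.} On $H_{\la_*}\otimes M_*^{\la_*}$, the operator $E_{\varpi_\om}$ acts as $\bar E_\om\otimes g_\om$, where $\bar E_\om=\bar g_\om\dot w_\om^{-1}$. So Lemma~\ref{lem:lattice}(2) gives
\begin{equation}\label{eq:comm}
\big(\bar E_\om\bar E_\eta\bar E_\om^{-1}\bar E_\eta^{-1}\big)\cdot\frac{c(\om,\eta)}{c(\eta,\om)}=(-1)^{\kappa(\varpi_\om,\varpi_\eta)}.
\end{equation}
The highest weight vector of $H_{\la_*}$ generates an irreducible $\hl$-module $\bigotimes_jH_j$. It is stable under $\bar g_\om$ and $\dot w_\om$, and hence under $\bar E_\om$. By Lemma~\ref{lem:levi}(1), the highest weight of $H_j$ is fixed by all of $\Z/n_j\Z$. So $n_j$ divides the level of $H_j$. Moreover, for every coweight $\mu$ of $SL_{n_j}$, the automorphism $\sigma_\mu$ is implemented on $H_j$. By Schur's lemma, $\bar E_\om$ is a tensor product of such operators. Thus we can compute \eqref{eq:comm} one factor at a time.

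\emph{Step 2: one factor.} Consider a factor $SL_n$, of level $l$. Its coweight lattice is $\Z^n/\Z(1,\dots,1)$. The commutators of the operators that implement the $\sigma_\mu$ define an alternating bicharacter $\beta$ on this lattice. It is invariant under the Weyl group. So $\beta(\eps_i,\eps_j)=s$ for all $i\neq j$, where $s^2=s^{n-1}=1$.

We claim that $s=(-1)^l$. If $n$ is even, both sides are $1$. If $n$ is odd, then $s=\beta(\eps_1-\eps_2,\eps_2-\eps_3)$. This equals $(-1)^l$ by Lemma~\ref{lem:lattice}(2), applied to $SL_n$ and the trivial subgroup.

Let $\mu,\nu\in\Z^n$ represent the components of $\varpi_\om$ and $\varpi_\eta$. Let $a$ and $b$ be the sums of their coordinates. Then
\[
\beta(\mu,\nu)=(-1)^{l(ab-\mu\cdot\nu)},\qquad\kappa(\mu,\nu)=l\,(\mu\cdot\nu-ab/n).
\]
So this factor contributes the sign $(-1)^{ab\,l(n-1)/n}$ to $c(\om,\eta)/c(\eta,\om)$.

\emph{Step 3: comparison with $F$.} Let $r$ be the order of $a$ modulo $n$, and write $a=a'n/r$. The sign in Step~2 is $(-1)^{a'b(n-1)l/r}$. The component of $o_\om$ in this factor is the average of $r$ coweights, with coordinate sums $0,n/r,\dots,(r-1)n/r$. Since $r\mid l$, its $\kappa$-pairing with $\nu$ is congruent to $-bl(r-1)/2r$ modulo $\Z$. So this factor contributes $(-1)^{b(r-1)l/r}$ to $F(\om,\eta)$.

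If $l/r$ is even, both signs are $1$. If $l/r$ is odd, then its divisor $n/r$ is odd, so $n\equiv r\pmod2$. Also $a'$ is odd if $r$ is even. Hence the two signs agree.
\end{proof}

\section{The modular matrix}\label{sec:S}

We now relate the traces of the $g_\om$ to Zhu's trace functions, and prove Theorem~\ref{thm:B}. For an irreducible $V_A$-module $M$, an element $\om\in A$ and $\la\in P^\om$, put
\[
\psi^\om_{M\la}=d_\la(\om)\,\Tr\big(g_\om|_{M^\la}\big).
\]
We regard $\psi^\om$ as a matrix. By Proposition~\ref{prop:twining}, for $x\in\ft^\om$ we have
\begin{equation}\label{eq:trace-g}
\Tr_M\,g_\om\,\ee(x(0))\,q^{L_0-c_V/24}=q^{\Delta_\om}\sum_{\la\in P^\om}\psi^\om_{M\la}\,\chi^\om_\la(x,\tau).
\end{equation}
Our goal is the identity $\tS\psi^\om=\psi^\om S^\om$ (Proposition~\ref{prop:intertwine}).

\subsection{Trace functions with a torus variable}
For $v\in V_A$ and $x\in\ft^\om$, put
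\[
Z_M(v,x,\tau)=\Tr_M\,o(v)\,\ee(x(0))\,q^{L_0-c_V/24}.
\]
We view this as a formal power series in $x$. The next lemma is of a well-known kind; compare \cite{Mi}.

\begin{lem}\label{lem:jacobi}
Suppose that $L[0]v=mv$, and that $x(n)v=0$ for all $x\in\ft^\om$ and $n\geq0$. Then the coefficients of $Z_M(v,x,\tau)$ are holomorphic in $\tau$, and
\[
Z_M(v,x/\tau,-1/\tau)=\tau^m\,\ee\big(\kappa(x,x)/2\tau\big)\sum_N\tS_{MN}\,Z_N(v,x,\tau).
\]
\end{lem}

\begin{proof}
Zhu's modes $x[n]\in\sum_{j\geq n}\CC x(j)$ satisfy the same relations as the $x(n)$, and $x[-1]$ raises the $L[0]$-degree by $1$. Zhu's recursion formula \cite[\S4.3]{Zhu} says that
\[
\Tr\,o(x[-1]u)\,q^{L_0}=\Tr\,x(0)\,o(u)\,q^{L_0}+\sum_{j\geq1}\mathsf E_{2j}(\tau)\Tr\,o(x[2j-1]u)\,q^{L_0}.
\]
Here the $\mathsf E_{2j}$ are Eisenstein series, and $\mathsf E_2(-1/\tau)=\tau^2\mathsf E_2(\tau)-\tau/2\pi i$. The proof only moves the modes $x(n)$ around the trace. So if $x(0)u=0$, the formula holds on each eigenspace of $x(0)$ in $M$.

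Let $t_n$ be the trace of $o(x[-1]^nv)\,q^{L_0}$ on the eigenspace with eigenvalue $a$. Then $t_{n+1}=a\,t_n+n\,\kappa(x,x)\,\mathsf E_2\,t_{n-1}$. Solving this recursion and summing over $a$, we get
\[
\sum_{n\geq0}\frac{(2\pi i)^n}{n!}Z_M(x[-1]^nv,\tau)=e^{(2\pi i)^2\kappa(x,x)\mathsf E_2(\tau)/2}\,Z_M(v,x,\tau).
\]
By Fact~\ref{fact:zhu}, the left hand side transforms by $\tau^m\tS$ under $(x,\tau)\mapsto(x/\tau,-1/\tau)$. The transformation of $\mathsf E_2$ gives the remaining factor.
\end{proof}

\subsection{Reduction to type $A$}
This is the step that uses the uniqueness of the fixed weight for $L_\om$.

\begin{prop}\label{prop:factor}
Let $\om\in A$ with $\psi^\om\neq0$. There are a vector $v\in J_\om$ as in Lemma~\ref{lem:jacobi} and a non-zero series $f\in\CC[[q]]$ such that, for all irreducible $M$,
\[
Z_M(v,x,\tau)=f\cdot\Tr_M\,g_\om\,\ee(x(0))\,q^{L_0-c_V/24}.
\]
\end{prop}

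\begin{proof}
For $\om=1$ we take the vacuum. In general, let $\fl$ be the Lie algebra of $L_\om$, and let $J'\subset J_\om$ be the $\hl$-submodule generated by $v_\varpi$. For $x\in\ft^\om$, the modes $x(n)$ commute with $\hl$, and $\kappa(x,\varpi)=0$. So $x(n)J'=0$ for $n\geq0$. Also $J'$ is stable under $L_n$ for $n\geq0$. Hence it is spanned by eigenvectors of $L[0]$.

\emph{Step 1: both operators are tensor products.} Decompose $M=\bigoplus_\beta H'_\beta\otimes M_\beta$, where the $H'_\beta$ are the irreducible integrable $\hl$-modules of the level given by $\kappa$. Let $L_0'$ be the Sugawara operator of $\hl$, and put $L_0''=L_0-L_0'$. The operators $L_0''$ and $x(0)$ act on the multiplicity spaces $M_\beta$.

For each $\beta$, choose an isomorphism $E_\beta'\colon H'_\beta\to H'_{\om\beta}$ that implements $\sigma_\varpi$. This choice does not involve $M$. By Schur's lemma,
\[
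E_\varpi=\bigoplus_\beta E'_\beta\otimes R_\beta,\qquad g_\om=\bigoplus_\beta E'_\beta\,\dot w_\om\otimes R_\beta,
\]
with isomorphisms $R_\beta\colon M_\beta\to M_{\om\beta}$. They commute with $x(0)$. They also commute with $L_0''$, because conjugation by $E_\varpi$ adds $\kappa(\varpi,\varpi)/2-\varpi(0)$ to both $L_0$ and $L_0'$.

Since $\varpi\in\fl$, all the other factors in \eqref{eq:vertex} act only on the $H'_\beta$. For $v\in J'$, the field $Y(v,z)$ is obtained from $Y(v_\varpi,z)$ by taking products with the currents of $\hl$. Hence
\[
Y(v,z)=\bigoplus_\beta Y_\beta(v,z)\otimes R_\beta\qquad(v\in J'),
\]
where the operators $Y_\beta(v,z)$ from $H'_\beta$ to $H'_{\om\beta}$ do not depend on $M$.

\emph{Step 2: only one summand contributes.} A summand contributes to either trace only if $\om\beta=\beta$. By Lemma~\ref{lem:levi}(1), there is at most one such $\beta$. It exists and occurs in some $M$, because $\psi^\om\neq0$. Fix this $\beta$, and scale $E'_\beta$ so that $E'_\beta\dot w_\om$ fixes the highest weight vector. Let $h$ be the lowest eigenvalue of $L_0'$ on $H'_\beta$.

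By Lemma~\ref{lem:signs}, applied to the factors of $\fl$, the automorphism $\gamma_\om$ of $\hl$ is pinned. All these factors fall into the trivial case. So Fact~\ref{fact:twining} shows that $E'_\beta\dot w_\om\,q^{L_0'}$ has trace $q^h$. Let $o_\beta(v)$ be the mode of $Y_\beta(v,z)$ that preserves degrees. Then the formula in the statement holds for every $v\in J'$, with
\[
f=\Tr_{H'_\beta}\,o_\beta(v)\,q^{L_0'-h}.
\]

\emph{Step 3: $f$ is non-zero for some $v$.} Let $Q\subset H'_\beta$ be the subspace of lowest degree. It is an irreducible $\fl$-module. Let $I\subset\End(Q)$ consist of the restrictions of the $o_\beta(v)$, for $v\in J'$. For $X\in\fl$ we have, on $Q$,
\[
o_\beta(X(0)v)=[X,o_\beta(v)],\qquad o_\beta(X(-1)v)=o_\beta(v)\,X.
\]
So $I$ is a two-sided ideal. By the commutator formula, every matrix coefficient of $Y_\beta$ can be expressed through matrix coefficients between vectors of $Q$. Since $Y_\beta(v_\varpi,z)\neq0$, we get $I\neq0$, and hence $I=\End(Q)$. So $o_\beta(v)$ has non-zero trace on $Q$ for some eigenvector $v\in J'$ of $L[0]$. This trace is the constant term of $f$.
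\end{proof}

\begin{prop}\label{prop:intertwine}
For every $\om\in A$, we have $\tS\,\psi^\om=\psi^\om S^\om$.
\end{prop}

\begin{proof}
We may assume that $\psi^\om\neq0$. Take $v$ and $f$ from Proposition~\ref{prop:factor}, and put $\phi=q^{\Delta_\om}f$. By \eqref{eq:trace-g},
\[
Z_M(v,x,\tau)=\phi(\tau)\sum_\la\psi^\om_{M\la}\,\chi^\om_\la(x,\tau).
\]
Comparing a non-zero coefficient in $x$, we see that $\phi$ is meromorphic on the upper half plane. Now apply Lemma~\ref{lem:jacobi} on the left and Proposition~\ref{prop:twining} on the right. Since the $\chi^\om_\la$ are linearly independent,
\[
\tau^m\,\phi(\tau)\;\tS\psi^\om=\ee(3\Delta_\om)\,\phi(-1/\tau)\;\psi^\om S^\om.
\]
So $\phi(-1/\tau)=\epsilon\,\tau^m\phi(\tau)$ for a non-zero constant $\epsilon$. Also $\phi(\tau+1)=\ee(\Delta_\om)\phi(\tau)$. Thus $SL_2(\Z)$ acts on $\CC\phi$, in weight $m$, by a character. The relation $(ST)^3=S^2$ in $SL_2(\Z)$ gives $\epsilon=\ee(-3\Delta_\om)$, and the claim follows.
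\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{subsec:proofB}
It remains to solve for $\tS$, using the orthogonality of projective characters.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(1) The commutator of a $2$-cocycle on an abelian group is an alternating bicharacter. So the first claim is Proposition~\ref{prop:commutator}. It follows that $F$ factors through the largest elementary abelian $2$-quotient of $A_*$. Choose a basis $(b_i)$ of this quotient. We can take $c(b_i,b_j)=F(b_i,b_j)$ for $i>j$, and $c(b_i,b_j)=1$ otherwise.

(2) Two cocycles on $A_*$ with values in $\CC^\times$ and with the same commutator differ by a coboundary. So after rescaling the vectors $v_{\varpi_\om}$, the cocycle of Proposition~\ref{prop:cocycle} is the given bicharacter $c$.

\emph{The labels.} Let $\la\in P_A$. Since $d_\la$ is a character, $\om\mapsto d_\la(\om)g_\om$ is a projective representation of $A_\la$ on $M^\la$ with cocycle $c$. By \eqref{eq:vertex}, it differs from $\rho_M$ in Fact~\ref{fact:modules} by scalars that do not depend on $M$. So the irreducible modules containing $H_\la$ correspond to the irreducible projective representations of $A_\la$ with cocycle $c$. These are classified by their restrictions to the radical $U_\la$ of the commutator, which acts by a $c$-character $\Psi_M$. Their characters are
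\begin{equation}\label{eq:proj-char}
\psi^\om_{M\la}=\begin{cases}\sqrt{|A_\la|/|U_\la|}\ \Psi_M(\om)&\text{if }\om\in U_\la,\\0&\text{if }\om\in A_\la\setminus U_\la.\end{cases}
\end{equation}

\emph{The sum over an orbit.} Fix $M$, and fix $\om,\eta\in A$. Let $\psi$ be the row of $\psi^\om$ indexed by $M$, and define a second row vector by $\psi'_\la=F(\om,\eta)\,\psi_{\eta\la}$. By Lemma~\ref{lem:covariance},
\[
(\psi'S^\om)_\mu=\ee(\mu(\varpi_\eta))\,(\psi S^\om)_\mu.
\]
The factor is $1$ if $\mu\in P_A$. If $\mu\notin P_A$, then no module contains $H_\mu$, so $(\psi S^\om)_\mu=0$ by Proposition~\ref{prop:intertwine}. Since $S^\om$ is invertible, we get $\psi'=\psi$. Using Lemma~\ref{lem:covariance} again, we see that for $\mu\in P_A$ the product $\psi_\la S^\om_{\la\mu}$ is constant as $\la$ runs over an $A$-orbit.

\emph{The formula.} Let $M$ contain $H_\la$, and let $N$ contain $H_\mu$. For $\om\in A_\mu$, Proposition~\ref{prop:intertwine} now reads
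\[
\sum_{N'}\tS_{MN'}\,\psi^\om_{N'\mu}=\frac{|A|}{|A_\la|}\,\psi^\om_{M\la}\,S^\om_{\la\mu},
\]
where the right hand side is $0$ if $\om\notin A_\la$. Multiply by the complex conjugate of $\psi^\om_{N\mu}$, and average over $A_\mu$. By orthogonality,
\[
\tS_{MN}=\frac{|A|}{|A_\la|\,|A_\mu|}\sum_{\om\in A_\la\cap A_\mu}\psi^\om_{M\la}\,S^\om_{\la\mu}\,\overline{\psi^\om_{N\mu}}.
\]
Inserting \eqref{eq:proj-char} gives \eqref{eq:FSS}.
\end{proof}

\section{The formula with ordinary characters}\label{sec:ordinary}

In this section we compare Theorem~\ref{thm:B} with the original conjecture. We write $S^{\mathrm{FSS}}$ for the right hand side of \eqref{eq:FSS}, taken with ordinary characters.

\subsection{A counterexample}\label{subsec:counter}
For $SL_2$ at level $2$, the weights are $0,1,2$. The non-trivial element $\om$ swaps $0$ and $2$. We have $\kappa(\varpi,\varpi)=1$ and $o_\om=\varpi/2$, so $\Delta_\om=1/8$. Hence
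\[
S=\frac12\begin{pmatrix}1&\sqrt2&1\\\sqrt2&0&-\sqrt2\\1&-\sqrt2&1\end{pmatrix},\qquad S^\om=\big(\ee(-3/8)\big),\qquad F(\om,\om)=-1.
\]

Now let $G=SL_2^9$, and write $C$ for the group $A$ of Theorem~\ref{thm:A}. It is even, because $J_\om$ has conformal weight $|\om|/2$. A weight $\la$ is a filling of the grid with the numbers $0,1,2$. Let $I(\la)$ be the set of boxes filled with $1$. Then $\om$ fixes $\la$ if and only if $\om\subset I(\la)$, and
\begin{equation}\label{eq:grid}
F(\om,\eta)=(-1)^{|\om\cap\eta|},\qquad S^\om_{\la\mu}=\ee(-3|\om|/8)\prod_{p\notin\om}S_{\la_p\mu_p}.
\end{equation}
Since $S_{11}$ is the only zero entry of $S$,
\begin{equation}\label{eq:support}
S^\om_{\la\mu}\neq0\quad\Longleftrightarrow\quad\om=I(\la)\cap I(\mu).
\end{equation}

Let $\om_{ij}\in C$ be the set of the four boxes outside row $i$ and column $j$. Let $\la_i$ be the weight with $0$ in row $i$ and $1$ elsewhere. Let $\mu_j$ be the weight with $0$ in column $j$ and $1$ elsewhere. These weights lie in $P_C$, and their stabilizers are
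\[
C_{\la_i}=\{1,\om_{i1},\om_{i2},\om_{i3}\},\qquad C_{\mu_j}=\{1,\om_{1j},\om_{2j},\om_{3j}\}.
\]
By \eqref{eq:grid},
\begin{equation}\label{eq:mermin}
F(\om_{ij},\om_{i'j'})=-1\quad\Longleftrightarrow\quad i\neq i'\text{ and }j\neq j'.
\end{equation}
In particular, $F$ is trivial on each of the six stabilizers, so they are untwisted.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:covariance}, replacing a representative $\la$ by $\eta\la$ multiplies the labels $\Psi$ by the character $F(\cdot,\eta)$. So the choice of representatives does not matter, and we include $0,\la_1,\la_2,\la_3$ among them. We compute the Verlinde sum
\[
\sum_{(\mu,\Phi)}\frac{S^{\mathrm{FSS}}_{(\la_1,1),(\mu,\Phi)}\,S^{\mathrm{FSS}}_{(\la_2,1),(\mu,\Phi)}\,S^{\mathrm{FSS}}_{(\la_3,1),(\mu,\Phi)}}{S^{\mathrm{FSS}}_{(0,1),(\mu,\Phi)}}.
\]
By \eqref{eq:support}, a non-zero term requires $I(\la_i)\cap I(\mu)\in C$ for all $i$. So $I(\mu)$ has the same pattern in all three rows, with an even number of boxes in each. Hence $I(\mu)$ is empty, or it is the complement of a column.

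Let $\epsilon_i=\pm1$ be the parity of the number of entries $2$ of $\mu$ outside row $i$. Every box lies outside two rows, so $\epsilon_1\epsilon_2\epsilon_3=1$.

\emph{Case $I(\mu)=\emptyset$.} The group $C$ acts freely on these $2^9$ weights, so there are $32$ labels. By \eqref{eq:FSS} and \eqref{eq:grid},
\[
S^{\mathrm{FSS}}_{(\la_i,1),(\mu,1)}=4\cdot\frac{\epsilon_i}{64}=\frac{\epsilon_i}{16},\qquad S^{\mathrm{FSS}}_{(0,1),(\mu,1)}=\frac{16}{512}=\frac1{32}.
\]
These labels contribute $32\cdot32/16^3=1/4$.

\emph{Case $I(\mu)=I(\mu_j)$.} There are $2^3$ such weights. They form two orbits, and each orbit carries four characters $\Phi$. So there are $8$ labels. In the entry for $\la_i$, only $\om_{ij}$ contributes, with the phase $\ee(-3/8)^4=-1$. We get
\[
S^{\mathrm{FSS}}_{(\la_i,1),(\mu,\Phi)}=-\frac{\epsilon_i}8\,\Phi(\om_{ij}),\qquad S^{\mathrm{FSS}}_{(0,1),(\mu,\Phi)}=\frac4{64}=\frac1{16}.
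\]
Since $\om_{1j}\om_{2j}\om_{3j}=1$, the values of $\Phi$ cancel in the product. These labels contribute $-8\cdot16/8^3=-1/4$.

There are three columns, so the sum is $1/4-3/4=-1/2$. The sums \eqref{eq:verlinde} are non-negative integers, so the FSS formula does not hold.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}\label{subsec:proofC}
Fix $c$ as in Theorem~\ref{thm:B}. For (1), we trivialize $c$ on all isotropic subgroups at once. For (2), we find a number that does not depend on the labelling and takes opposite values on $\tS$ and $S^{\mathrm{FSS}}$.

\begin{proof}[Proof of Theorem~\ref{thm:C}(1)]
Let $R$ be the radical of $F$ on $A_*$. By Theorem~\ref{thm:B}(1), the quotient $A_*/R$ is a symplectic vector space over $\mathbb F_2$. By assumption its dimension is at most $3$, so it is $0$ or $2$. In the first case, $A_*$ is isotropic. In the second case, $A_*$ is the union of three maximal isotropic subgroups, and any two of them meet in $R$.

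On an isotropic subgroup, $c$ is symmetric, and hence a coboundary. So we can choose a $c$-character of $R$ and extend it to each maximal isotropic subgroup. This gives a function $\chi$ on $A_*$, with values in the roots of unity, whose restriction to every isotropic subgroup is a $c$-character.

Each $U_\la$ is isotropic. So $\Psi\mapsto\Psi/\chi$ is a bijection from its $c$-characters to its ordinary characters. This substitution does not change $\Psi(\om)\overline{\Phi(\om)}$. So the claim follows from Theorem~\ref{thm:B}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
\emph{The model.} By assumption, there is a surjection $\pi\colon A\to C$. Write $A=\prod_s\Z/N_s\Z$, and identify $A$ with the group $\Om'$ of $G'=\prod_sSL_{N_s}$. Give every factor of $G'$ a level $l$ divisible by all $N_s$. Let $\nu$ be the weight with components $(l/N_s)\rho$. It is fixed by $\Om'$.

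We claim that for sufficiently divisible $l$, the following hold on $G'$:
\[
\Om'\text{ is even},\qquad\nu\in P_{\Om'},\qquad F=1,\qquad S^\om_{\nu\nu}>0\ \text{ for all }\om\in\Om'.
\]
The first three conditions, and the condition $\Delta_\om\in\Z$, only ask that finitely many fixed rational multiples of $l$ are integers. For the last one, note that $\xi_\nu$ does not depend on $l$. So the sum in \eqref{eq:KP} is periodic in $l$. For $l=0$ we have $\breve S=(1)$. This proves the claim.

Let $G=SL_2^9\times G'$, with the levels $2$ and $l$. Embed $A$ by $\om\mapsto(\pi(\om),\om)$. The image is even, and its pairing $F$ is pulled back from $C$. Consider the weights $(\la_i,\nu)$ and $(\mu_j,\nu)$ in $P_A$. Their stabilizers are $\pi^{-1}(C_{\la_i})$ and $\pi^{-1}(C_{\mu_j})$, and they are untwisted. Let $\la_i^+$ and $\mu_j^+$ be any representatives of their orbits.

\emph{An invariant.} For a matrix $\Sigma$ indexed by labels, put
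\[
\mathcal I(\Sigma)=\sum_{\Psi_1,\Psi_2,\Psi_3}\ \sum_{\Phi_1,\Phi_2,\Phi_3}\ \prod_{i,j=1}^3\Sigma_{(\la_i^+,\Psi_i),(\mu_j^+,\Phi_j)}.
\]
This does not change if we permute the labels over each orbit. So it suffices to show that $\mathcal I(\tS)\neq\mathcal I(S^{\mathrm{FSS}})$.

Expand $\mathcal I(S^{\mathrm{FSS}})$ by \eqref{eq:FSS}. We get a sum over $3\times3$ arrays $(\eta_{ij})$ of elements of $A$. By \eqref{eq:support}, a non-zero term has $\pi(\eta_{ij})=\om_{ij}$. The sums over the characters force every row and every column of the array to have product $1$. Let $\mathcal A$ be the set of arrays with these properties. Then
\[
\mathcal I(S^{\mathrm{FSS}})=b\sum_{(\eta_{ij})\in\mathcal A}\ \prod_{i,j}S^{\eta_{ij}}_{\la_i^+\mu_j^+}
\]
for a constant $b>0$. The set $\mathcal A$ is not empty: lift the four elements $\om_{ij}$ with $i,j\leq2$, and complete the rows and columns. In every term, the factors from $SL_2^9$ give the same non-zero number, and the factors from $G'$ are positive. Hence $\mathcal I(S^{\mathrm{FSS}})\neq0$.

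\emph{The sign.} By Theorem~\ref{thm:B}, we can expand $\mathcal I(\tS)$ in the same way, with $c$-characters. Let $u_\eta$ be the basis of the twisted group algebra, so that $u_\eta u_{\eta'}=c(\eta,\eta')u_{\eta\eta'}$. For an array in $\mathcal A$, the elements
\[
r_i=u_{\eta_{i1}}u_{\eta_{i2}}u_{\eta_{i3}},\qquad s_j=u_{\eta_{1j}}u_{\eta_{2j}}u_{\eta_{3j}}
\]
are signs. We have $\prod_j\Psi_i(\eta_{ij})=r_i$ and $\prod_i\Phi_j(\eta_{ij})=s_j$. So the term of this array is multiplied by $r_1r_2r_3/s_1s_2s_3$.

The numerator and the denominator are products of the same nine elements, in different orders. A pair of positions $(i,j)$, $(i',j')$ changes its order exactly when $i<i'$ and $j>j'$. There are nine such pairs, and each of them anticommutes by \eqref{eq:mermin}. This is the argument of the Mermin--Peres square, and it gives
\begin{equation}\label{eq:square}
r_1r_2r_3=-s_1s_2s_3.
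\end{equation}
Therefore $\mathcal I(\tS)=-\mathcal I(S^{\mathrm{FSS}})\neq0$.
\end{proof}

\begin{rem}
One can see the correction at work in Theorem~\ref{thm:A}. Repeat that computation with $c$-characters $\Psi_1,\Psi_2,\Psi_3$ and $\eta_{ij}=\om_{ij}$. Column $j$ then contributes $\delta_j/4$, where $\delta_j=-s_j\prod_i\Psi_i(\om_{ij})$. By \eqref{eq:square}, we have $\delta_1\delta_2\delta_3=1$. With ordinary characters this product is $-1$, which is the source of the value $-1/2$.
\end{rem}

\end{document}
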